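\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate,1]{label=(\roman*)}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand\R{\mathbb R}
\newcommand\E{\mathbb E}
\newcommand\calW{\mathcal W}
\newcommand\eps{\varepsilon}
\newcommand\id{\mathrm{id}}
\newcommand\intd{\mathop{}\!\mathrm{d}}
\DeclareMathOperator\tr{tr}

\title{Expanding embeddings of sets of small volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every open set $U\subset\R^n$ of finite volume has a smooth embedding into a ball of volume $C(n)|U|$ that does not shorten any curve.
This solves Guth's sponge problem in every dimension.
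The proof starts from the principle, familiar from the theory of Alberti representations, that a set of small measure has a normal direction at most of its points.
We give a quantitative, constructive form of this principle and use it to corrugate an arbitrary set of small measure.
\end{abstract}

\section{Introduction}

A smooth map $\Phi\colon U\to\R^n$ on an open set $U\subset\R^n$ is \emph{expanding} if
\[
|D\Phi(x)v|\geq|v|\qquad\text{for all }x\in U,\ v\in\R^n.
\]
An expanding embedding decreases neither the length of curves in $U$ nor the volume $|U|$.
It can still reduce the diameter of $U$ enormously, by bending $U$ and closing up its holes, as happens when a sponge is squeezed.

How much bending is possible depends on the structure of sets of small measure.
Alberti, Cs\"ornyei and Preiss \cite{ACP} showed that planar null sets have tangent fields.
In any dimension, De Philippis and Rindler \cite{DPR} showed that a singular measure cannot be decomposed into curves in $n$ independent directions.
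Bate and Weigt \cite[Section~2.2]{BW} made this quantitative: $n$ independent and sufficiently regular decompositions force the support of a measure to have a definite volume.
Thus a set of small volume must be thin in some direction.

Thinness has been used with great success to construct maps that \emph{collapse} small sets.
A typical Lipschitz map sends a purely unrectifiable set of finite measure to a null set \cite{Bate,BW}, and G\'asp\'ar \cite{Gaspar} has recently solved Laczkovich's problem by mapping any set of positive measure onto a cube.
This article asks what can be achieved when collapsing is forbidden.

The basic question here is Guth's \emph{sponge problem}; see \cite{Guth17,GA}.
It asks whether every open subset of $\R^n$ of sufficiently small volume, depending only on $n$, has an expanding embedding into the unit ball.
We show that it does.

\begin{theorem}
\label{thm-sponge}
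For each $n$ there is a constant $C_n$ such that every open $U\subset\R^n$ with $|U|<\infty$ has a smooth expanding embedding into $B(0,C_n|U|^{1/n})$.
\end{theorem}

The set $U$ may be unbounded, and nothing is assumed about its boundary or its topology.
The radius is optimal up to the value of $C_n$.
To our knowledge the problem was open for every $n\geq2$.
The closest earlier results are Guth's width-volume inequality \cite{Guth07}, discussed below, and a theorem of Glynn-Adey \cite{GA}, who embeds bounded Jordan measurable planar sets of small area into a strip of unit height.
For $n=1$ one simply translates the components of $U$, so we assume $n\geq2$ from now on.

Theorem \ref{thm-sponge} is obtained by composing two maps.
For an invertible matrix $M$, write $|M|$ for its operator norm, and
\[
\lambda(M)=|M^{-1}|^{-1},\qquad\kappa(M)=\max\{|M|,|M^{-1}|\}.
\]
The first map squeezes a set into a ball of the right size, with distortion that is bounded on average.

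\begin{theorem}
\label{thm-crumple}
For each $1\leq p<\infty$ there is a $C=C(n,p)$ such that, for every measurable $E\subset\R^n$ with $0<|E|<\infty$, there is a smooth embedding $\Psi\colon\R^n\to B(0,2|E|^{1/n})$ with
\[
\int_E\kappa(D\Psi)^p\leq C|E|.
\]
\end{theorem}

The second map stretches every direction by a prescribed amount without moving any point far.

\begin{theorem}
\label{thm-stretch}
Let $V\subset\R^n$ be open and let $d\colon V\to[1,\infty)$ be continuous with $P=\int_Vd^{8n+2}<\infty$.
Then there is a smooth embedding $\Theta\colon V\to\R^n$ with
\[
\lambda(D\Theta)\geq d\qquad\text{and}\qquad|\Theta-\id|\leq C_nP^{1/n}.
\]
\end{theorem}

We have not tried to optimise the constants or the exponent, and we claim no upper bound for the derivative of the embedding in Theorem \ref{thm-sponge}.

\subsection{Consequences of Theorem \ref{thm-sponge}}

The inverse of an expanding embedding is locally 1-Lipschitz, so it does not increase any Hausdorff measure.
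Pulling back a family of parallel planes therefore gives the following.

\begin{corollary}
Let $1\leq k<n$ and let $U\subset\R^n$ be open with $|U|<\infty$.
There is a smooth submersion $U\to\R^{n-k}$ all of whose fibres have $\mathcal H^k$ measure at most $C_n|U|^{k/n}$.
\end{corollary}

This is a form of the width-volume inequality \cite{Guth07} in which the sweepout is a smooth foliation.
More generally, any invariant of open sets that is monotone under expanding embeddings is bounded on $U$ by its value on a ball of comparable volume.

By \cite[Theorem~1.12]{Gaspar}, $U$ can be mapped \emph{onto} a cube of comparable volume by a 1-Lipschitz map.
Theorem \ref{thm-sponge} gives a comparison in the other direction: $U$ is the image of an open subset of a cube of comparable volume under a locally 1-Lipschitz diffeomorphism.

\subsection{First steps in the proof of Theorem \ref{thm-sponge}}

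If $U$ is a very thin neighbourhood of a hypersurface, it can be squeezed using the corrugations of Nash \cite{Nash} and Kuiper \cite{Kuiper}.
A general set of small density $\delta$ contains no distinguished hypersurface.
As a substitute, we find scales, varying from point to point, at which there is a function $w$ of small oscillation whose gradient is close to a fixed unit vector $\nu$ on most of the set.
Such a $w$ witnesses the absence of a regular family of curves in the direction $\nu$, and so is a constructive counterpart to the estimate of \cite{BW}.
It also plays the role of the signed distance to the hypersurface in a corrugation.

Two obstacles remain.
\begin{enumerate}
\item The accuracy with which we find $\nu$ is only a small power of $1/\log(1/\delta)$.
If we halved the diameter repeatedly, the resulting errors would not be summable.
We instead corrugate from coarse to fine scales, and choose each corrugation to correct the errors of its predecessors.
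This shrinks the set by a power of $\delta$ at the cost of a \emph{single} logarithmic error, and such errors can be summed.
\item Corrugation only works on most of the set.
The remainder must be stretched in all directions, including the tangential ones, while almost nothing is shortened elsewhere.
We do this by alternating small random tilts with large stretches in the normal direction.
\end{enumerate}
The idea of repairing a small exceptional set by stretching it is used for the Jacobian of planar maps by Fischer and Kneuss \cite{FK}.

In Section \ref{sec-prelim} we set up variable scales and construct the vector fields on which everything rests.
Section \ref{sec-three} contains three lemmas, which find the normal directions, perform one corrugation and perform one stretch.
These are iterated in Section \ref{sec-main}.

\section{Preliminaries}
\label{sec-prelim}

Balls $B(x,r)$ are open and $a\otimes b=ab^T$.
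Unless stated otherwise, the positive constants $c,C$, and those implicit in $\lesssim$ and $O(\cdot)$, depend only on $n$.
By a diffeomorphism we mean a smooth diffeomorphism of $\R^n$.

A smooth map of $\R^n$ that has an invertible derivative everywhere, and that agrees with a diffeomorphism outside a compact set, is a proper local diffeomorphism.
It is therefore a covering map, and hence a diffeomorphism.
We use this without further comment.

\subsection{Gauges}

\begin{definition}
A \emph{gauge} is a 1-Lipschitz function $r\colon\R^n\to(0,\infty)$ that is bounded and bounded away from zero.
It is \emph{$\delta$-sparse} for a compact set $K$ if
\[
|K\cap B(x,r(x))|\leq\delta\,r(x)^n\qquad\text{for all }x\in\R^n.
\]
\end{definition}

If $r$ is $\delta$-sparse and $0<a\leq1$, then $ar$ is $a^{-n}\delta$-sparse.

Given a gauge $r$, take a maximal family of points $x_k$ for which the balls $B(x_k,r(x_k)/100)$ are disjoint.
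The balls $B(x_k,r(x_k)/10)$ cover $\R^n$.
The balls $B_k=B(x_k,r(x_k)/4)$ form a locally finite family of bounded overlap, and $\frac34r(x_k)\leq r\leq\frac54r(x_k)$ on $B_k$.
Hence there are smooth $\chi_k\geq0$, supported in $B_k$, with
\[
\sum_k\chi_k^2=1,\qquad|D\chi_k|\lesssim r^{-1},\qquad|D^2\chi_k|\lesssim r^{-2}.
\]
We call $(x_k,B_k,\chi_k)$ the \emph{partition} for $r$.

\subsection{Vector fields with positive derivative on a small set}

The next lemma combines optimal transport with a proximal map.
Proximal maps are also the tool of \cite{Gaspar}, and we claim no novelty for this step.

\begin{lemma}
\label{potential}
For every bounded open $N\subset\R^n$ there is a convex $u\in C^{1,1}(\R^n)$ with $|\nabla u|\lesssim|N|^{1/n}$, with $0\leq D^2u\leq I$ almost everywhere, and with $\Delta u\geq1$ almost everywhere in $N$.
\end{lemma}

\begin{proof}
If $N$ is empty take $u=0$.
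Otherwise choose $R$ with $|B(0,R)|=3^n|N|$.
By the theorem of Brenier and McCann \cite{Brenier,McCann}, there is a convex $\varphi$ whose gradient pushes $3^n$ times Lebesgue measure on $N$ forward to Lebesgue measure on $B(0,R)$.
Replacing $\varphi$ by the supremum of its tangent planes at points of $N$, we may suppose that it is $R$-Lipschitz on $\R^n$.
Its subdifferential satisfies
\begin{equation}
\label{MA}
|\partial\varphi(G)|\geq3^n|G|\qquad\text{for every open }G\subset N.
\end{equation}

The function $w(y)=\max_h(\varphi(y+h)-|h|^2/2)$ is convex and $R$-Lipschitz.
Fix $y$, let $h$ be a maximiser and put $x=y+h$.
Then
\begin{equation}
\label{touch}
\varphi(z)\leq\varphi(x)+\langle h,z-x\rangle+|z-x|^2/2\qquad\text{for all }z.
\end{equation}
It follows that $\partial\varphi(x)=\{h\}$.
Since $w(y')\geq\varphi(y'+h)-|h|^2/2\geq w(y)+\langle h,y'-y\rangle$ for all $y'$, we also have $h\in\partial w(y)$.

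We claim that $x\notin N$.
Otherwise, put $Q(z)=\varphi(x)+\langle h,z-x\rangle+|z-x|^2-t$ and $G=\{\varphi>Q\}$.
For small $t>0$, \eqref{touch} gives $x\in G\subset B(x,\sqrt{2t})\subset N$.
If $\xi\in\partial\varphi(z_0)$ with $z_0\in G$, then $Q-\langle\xi,\cdot\rangle$ is smaller at $z_0$ than at any point outside $G$, so it attains its minimum in $G$.
Thus $\partial\varphi(G)\subset\nabla Q(G)$.
The latter set has measure $2^n|G|$, which contradicts \eqref{MA}.

Now let $u(x)=\min_y(w(y)+|x-y|^2/2)$ and $f=\id-\nabla u$.
By \cite{Moreau}, $u$ is convex and $C^{1,1}$ with $0\leq D^2u\leq I$, and $f(x)=y$ if and only if $x-y\in\partial w(y)$.
In particular $|\nabla u|\leq R$.
If $w$ is differentiable at $y$, then $f^{-1}(y)$ is a single point, and by the claim this point is not in $N$.
Hence $|f(N)|=0$.
By the area formula $\det(I-D^2u)=0$ almost everywhere in $N$, so $D^2u$ has the eigenvalue $1$ there.
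\end{proof}

We need a version of $\nabla u$ that is small relative to one sparse gauge and smooth relative to another.

\begin{lemma}
\label{refine}
Let $K$ be compact, let $0<\eps\leq c$, and let $r$ be a $\delta$-sparse gauge for $K$ with $\delta\leq\eps^n$.
Then there exist
\begin{enumerate}
\item an $\eps^{-3n}\delta$-sparse gauge $r'\leq\eps r$;
\item a continuous field of symmetric matrices $0\leq A\leq I$ with $\tr A\geq1$ on $K$;
\item a smooth $\psi\colon\R^n\to\R^n$, supported within distance $\sup r$ of $K$, with
\[
|\psi|\lesssim\eps r,\qquad|D\psi-A|\lesssim\eps,\qquad|D^2\psi|\lesssim\eps/r'.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\delta_1=\eps^{-n}\delta$ and
\[
s(x)=\max\{t\in[0,r(x)]:|K\cap B(x,t)|\geq\delta_1t^n\}.
\]
Sparseness gives $s\leq\eps r$.
Choose $0<s_0\leq\eps\inf r$ so small that the open $s_0$-neighbourhood $K'$ of $K$ satisfies $|K'\setminus K|\leq\delta(\inf r)^n$.
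Set
\[
\sigma(x)=\max\Bigl\{s_0,\ \sup_y\bigl(s(y)-|x-y|\bigr)\Bigr\},\qquad N=K'\cup\bigcup_yB(y,s(y)).
\]
Then $\sigma$ is a gauge with $s\leq\sigma\leq\eps r$, and it is $\delta_1$-sparse by the maximality of $s$.
The open set $N$ lies within $2\eps\sup r$ of $K$, and it contains $B(x,\sigma(x))$ for every $x\in K$.

Let $(x_k,B_k,\chi_k)$ be the partition for $r$.
Every ball $B(y,s(y))$ that meets $B_k$ is contained in $B(x_k,r(x_k))$.
By the Vitali covering lemma, the union of these balls has measure
\[
\lesssim\delta_1^{-1}|K\cap B(x_k,r(x_k))|\leq\eps^nr(x_k)^n.
\]
Also $|K'\cap B_k|\leq2\delta r(x_k)^n$, so $|N\cap B_k|\lesssim\eps^nr(x_k)^n$.
Let $u_k$ be given by Lemma \ref{potential} for $N\cap B_k$, and put
\[
g=\sum_k\chi_k^2\nabla u_k,\qquad A_0=\sum_k\chi_k^2D^2u_k.
\]
Then $g$ is Lipschitz, $|g|\lesssim\eps r$ and $Dg=A_0+O(\eps)$.
Moreover $0\leq A_0\leq I$, and $\tr A_0\geq1$ almost everywhere in $N$.

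Let $(\tilde x_l,\tilde B_l,\tilde\chi_l)$ be the partition for $\sigma$, and let $\beta_l$ be a standard mollifier of radius $\eps\sigma(\tilde x_l)$.
Define
\[
\psi=\sum_l\tilde\chi_l^2\,(g*\beta_l),\qquad A=\sum_l\tilde\chi_l^2\,(A_0*\beta_l),\qquad r'=\eps^2\sigma.
\]
Property (i) is immediate, and (ii) holds because $B(x,\sigma(x))\subset N$ for $x\in K$.
On $\tilde B_l$ we have
\[
|g*\beta_l-g|\lesssim\eps\sigma,\qquad D(g*\beta_l)=A_0*\beta_l+O(\eps),\qquad|D^2(g*\beta_l)|\lesssim(\eps\sigma)^{-1}.
\]
Since the derivatives of $\sum_l\tilde\chi_l^2$ vanish, the estimates in (iii) follow from the product rule.
Finally, $g$ is supported in those $B_k$ that meet $N$, which gives the claim on the support.
\end{proof}

\section{Three lemmas}
\label{sec-three}

Our first lemma finds the normal directions.
The maps $\id-\psi$ from Lemma \ref{refine} are almost contractions.
If we compose many of them, from fine to coarse scales, then one of them must have very little left to contract.

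\begin{lemma}
\label{normals}
Let $J\geq1$ be an integer and $0<\eps\leq c/J$.
Let $\mu$ be a finite Borel measure on a compact set $K$, and let $r$ be a $\delta$-sparse gauge for $K$ with $\delta\leq\eps^{3nJ}$.
Then there are gauges $r_*\leq\rho\leq\eps r$, of which $r_*$ is $\eps^{-3nJ}\delta$-sparse, with the following property.

For each ball $B_k$ of the partition for $\rho$ that meets $K$, there are a unit vector $\nu_k$ and a smooth function $w_k$ such that
\[
|w_k|\lesssim\eps\rho,\qquad|\nabla w_k|\leq3,\qquad|D^2w_k|\lesssim1/r_*
\]
and
\begin{equation}
\label{normal-error}
\sum_k\int_{B_k}|\nabla w_k-\nu_k|^2\intd\mu\lesssim\frac{\mu(K)}J.
\end{equation}
\end{lemma}

\begin{proof}
Put $r_0=r$.
For $1\leq j\leq J$, let $r_j,A_j,\psi_j$ be given by Lemma \ref{refine} applied to $r_{j-1}$.
Define $f_J=\id$ and $f_{j-1}=f_j-\psi_j\circ f_j$.
As $r_j\leq\eps r_{j-1}$, downward induction gives $|f_j-\id|\lesssim\eps r_j$.
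Therefore $D\psi_j\circ f_j=A_j+O(\eps)$, and
\[
Df_{j-1}=(I-A_j+O(\eps))Df_j.
\]
It follows that $|Df_j|\leq(1+C\eps)^J\leq2$.
Similarly $|D^2f_{j-1}|\leq(1+C\eps)|D^2f_j|+C\eps/r_j$, so that $|D^2f_j|\lesssim1/r_J$ for all $j$.

Since $(I-A_j)^2\leq I-A_j$,
\[
\tr(Df_{j-1}^TDf_{j-1})\leq\tr(Df_j^TDf_j)-\tr(Df_j^TA_jDf_j)+C\eps.
\]
Summing over $j$ and integrating, we find a $1\leq j\leq J$ with
\begin{equation}
\label{pigeon}
\int\tr(Df_j^TA_jDf_j)\intd\mu\lesssim\frac{\mu(K)}J.
\end{equation}
Set $\rho=r_j$ and $r_*=r_J$.
If $B_k$ contains a point $y_k\in K$, then $\tr A_j(y_k)\geq1$, so there is a unit vector $\nu_k$ with $A_j(y_k)\geq\frac1n\nu_k\otimes\nu_k$.
Put $w_k(x)=\langle\nu_k,x-f_j(x)\rangle$.
By Lemma \ref{refine} (iii), $A_j$ varies by $O(\eps)$ on $B_k$.
Hence, on $B_k$,
\[
|\nabla w_k-\nu_k|^2=|Df_j^T\nu_k|^2\leq n\tr(Df_j^TA_jDf_j)+C\eps.
\]
Now \eqref{normal-error} follows from \eqref{pigeon} and the bounded overlap of the $B_k$.
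\end{proof}

The second lemma performs one corrugation.
Fix an integer $q\geq n$.
In this lemma, and in Propositions \ref{round} and \ref{relative}, constants may also depend on $q$.
For an invertible matrix $M$, let $h=MM^T$ and
\[
W(M)=\tr h^q+\tr h^{-q}\geq2n,\qquad Z(M)=h^q-h^{-q}.
\]
Write $Z=Z^+-Z^-$ for the decomposition into positive and negative parts.
For $a\geq1$ put $b=a+a^{-1}-2$; then $b\leq a-a^{-1}$ and $a\leq1+b+\sqrt b$.
Applying this to the eigenvalues of $h^q$ or their inverses gives
\begin{equation}
\label{W-basic}
W-2n\leq\tr Z^++\tr Z^-,\qquad\kappa^{2q}\leq1+(W-2n)+\sqrt{W-2n}.
\end{equation}
If $F^TF=I+\Delta$ with $|\Delta|\leq1/2$, then $FhF^T$ is similar to $h(I+\Delta)$.
Expanding the powers $\pm q$ of this matrix yields
\begin{equation}
\label{W-expand}
W(FM)=W(M)+q\tr(Z(M)\Delta)+O\bigl(|\Delta|^2W(M)\bigr).
\end{equation}

A smooth field $M$ of invertible matrices on $\R^n$ is \emph{adapted} to a gauge $r$ if $|(\partial_eM)M^{-1}|\leq1/r$ for all unit vectors $e$.
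By Gr\"onwall's inequality, we then have
\begin{equation}
\label{slow}
M(x)M(y)^{-1}=I+O\bigl(|x-y|/r(y)\bigr)\qquad\text{if }|x-y|\leq r(y)/2.
\end{equation}
For a probability measure $\mu$ put $\calW(M,\mu)=\int(W(M)-2n)\intd\mu$.

One should think of $M$ as the derivative of the map constructed so far, divided by the factor by which we wish to have expanded.
The lemma increases this factor and, at the same time, moves $M$ towards the isometries.

\begin{lemma}
\label{corrugate}
There is an $\alpha_0>0$ such that the following holds for $0<\alpha\leq\alpha_0$ and $t=\alpha^2/(2n)$.
Let $\mu$ be a probability measure on a compact set $K$.
Let $M$ be adapted to a gauge $r$ that is $\delta$-sparse for $K$, where $\delta\leq\exp(-\alpha^{-5})$.
Then there is a diffeomorphism $S$ with $\kappa(DS)\leq2$ and $|S-\id|\leq\alpha\sup r$ such that
\[
M'=(1+t)^{-1/2}(DS\cdot M)\circ S^{-1}
\]
has the following properties.
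\begin{enumerate}
\item $M'$ is adapted to a gauge $r'$ that is $\exp(\alpha^{-5})\delta$-sparse for $S(K)$ and satisfies $\sup r'\leq\frac12\sup r$.
\item $\calW(M',S_\#\mu)\leq(1-t/2)\calW(M,\mu)+C\alpha^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Abbreviate $W=W(M)$ and $Z=Z(M)$.
Apply Lemma \ref{normals} to the measure $W\mu$ with $J=\lceil\alpha^{-4}\rceil$ and $\eps=\alpha^6$.
Below, $(x_k,B_k,\chi_k)$ is the partition for $\rho$, and sums are over the finitely many $k$ for which $B_k$ meets $K$.
The function $\omega=\sum_k1_{B_k}|\nabla w_k-\nu_k|$ is bounded by $C$.
By \eqref{normal-error} and Cauchy--Schwarz,
\begin{equation}
\label{omega}
\int\omega W\intd\mu\lesssim\alpha^2\int W\intd\mu.
\end{equation}

If $Z^-(x_k)\neq0$, let $e_k$ be a unit eigenvector for the least eigenvalue of $Z(x_k)$.
Otherwise let $e_k=0$.
Since $\rho\leq\eps r$, \eqref{slow} gives $|Z-Z(x_k)|\lesssim\eps W$ on $B_k$, and so
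\begin{equation}
\label{direction}
\langle Ze_k,e_k\rangle\leq-\tfrac1n\tr Z^-+C\eps W\qquad\text{on }B_k.
\end{equation}
Write $e_k=a_k\nu_k+b_k\xi_k$, where $\xi_k$ is a unit vector orthogonal to $\nu_k$, and put
\[
z_k=a_kb_k\xi_k+\tfrac12(a_k^2-b_k^2)\nu_k,\qquad\ell_k=\alpha^3\rho(x_k),\qquad\theta_k(x)=\frac{\langle\xi_k,x\rangle}{\ell_k}+\vartheta_k.
\]
Here the phases $\vartheta_k$ are independent and uniformly distributed in $[0,2\pi]$.
Define
\[
S=\id+\alpha\sum_k\sqrt2\,b_k\chi_k\bigl(\ell_k\sin\theta_k\,\nu_k-w_k\cos\theta_k\,\xi_k\bigr)+\alpha^2\sum_k\chi_k^2w_kz_k.
\]
Both $\ell_k/\rho$ and $|w_k|/\ell_k$ are $O(\alpha^3)$ on $B_k$.
Therefore
\[
DS=I+\alpha\Omega+\alpha^2H+O(\alpha\omega+\alpha^4),
\]
where
\[
\Omega=\sum_k\sqrt2\,b_k\chi_k\cos\theta_k\,(\nu_k\otimes\xi_k-\xi_k\otimes\nu_k),\qquad H=\sum_k\chi_k^2\,z_k\otimes\nu_k.
\]
In particular $|DS-I|\lesssim\alpha$.
So for small $\alpha_0$ and every choice of phases, $S$ is a diffeomorphism with $\kappa(DS)\leq2$ and $|S-\id|\leq\alpha\sup r$.

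We also have $|D^2S|\lesssim(\alpha^3r_*)^{-1}$.
By the chain rule, $M'$ is adapted to the gauge $r'=c\alpha^3r_*\circ S^{-1}$.
The ball of radius $r'(S(x))$ about $S(x)$ lies in $S(B(x,r_*(x)))$, so $r'$ is $C\alpha^{-3n}\eps^{-3nJ}\delta$-sparse for $S(K)$.
The factor in front of $\delta$ is $\exp(O(\alpha^{-4}\log(1/\alpha)))$, which proves (i).

For (ii), let $F=(1+t)^{-1/2}DS$.
Since $\Omega$ is antisymmetric,
\[
F^TF-I=\alpha^2\Gamma-tI+O(\alpha\omega+\alpha^3),\qquad\Gamma=\Omega^T\Omega+H+H^T.
\]
The phases are independent, so the mixed terms in $\Omega^T\Omega$ have expectation zero.
Hence
\[
\E\Gamma=\sum_k\chi_k^2\bigl(b_k^2(\xi_k\otimes\xi_k+\nu_k\otimes\nu_k)+z_k\otimes\nu_k+\nu_k\otimes z_k\bigr)=\sum_k\chi_k^2\,e_k\otimes e_k.
\]
On $K$ we have $\sum_k\chi_k^2=1$.
There, \eqref{direction}, $\alpha^2=2nt$ and \eqref{W-basic} give
\begin{align*}
\tr\bigl(Z(\alpha^2\E\Gamma-tI)\bigr)&\leq-2t\tr Z^--t(\tr Z^+-\tr Z^-)+C\alpha^3W\\
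&\leq-t(W-2n)+C\alpha^3W.
\end{align*}
Combining this with \eqref{W-expand} and \eqref{omega}, we obtain
\[
\E\,\calW(M',S_\#\mu)\leq(1-qt)\calW(M,\mu)+C\alpha^3\bigl(\calW(M,\mu)+2n\bigr).
\]
If $\alpha_0$ is small, (ii) therefore holds for some choice of phases.
\end{proof}

A corrugation shortens some curves in the complement of $K$.
The third lemma avoids this almost entirely, at the price of a large derivative.
It is essential that the proportion of balls on which the construction fails is much smaller than the reciprocal of its Jacobian.

\begin{lemma}
\label{stretch}
There are $T_0,C_0$, depending only on $n$, such that the following holds for $T\geq T_0$.
Let $\overline B(x_i,s_i)$ be finitely many closed balls with weights $a_i>0$, and put
\[
\varrho=\exp(C_0\log^2T)\Bigl(\sum_is_i^n\Bigr)^{1/n}.
\]
Then there is a diffeomorphism $\Theta$ such that
\begin{enumerate}
\item $\lambda(D\Theta)\geq1-1/T$ and $|D\Theta|\leq T^8$ everywhere;
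\item $|\Theta-\id|\leq\varrho$, and $\Theta=\id$ outside $\bigcup_i\overline B(x_i,\varrho)$;
\item $\lambda(D\Theta)\geq T$ on all of $\overline B(x_i,s_i)$, except for a set of indices of total weight at most $T^{-8n-2}\sum_ia_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ be the union of the balls, and put
\[
\eta=T^{-2},\qquad\tau=T^7,\qquad\eps=T^{-10}.
\]
We construct $\Theta$ in $N=\lceil C_1\log T\rceil$ steps, where $C_1=C_1(n)$ is chosen below.
We start from the identity and the constant gauge $r_0=T^{60(N+1)}(\sum_is_i^n)^{1/n}$, which is $CT^{-60n(N+1)}$-sparse for $K$.

Suppose that we have a diffeomorphism $\Theta$ and a $\delta$-sparse gauge $r$, with $\delta\leq T^{-40n}$, such that $M=D\Theta$ satisfies
\begin{equation}
\label{state}
\lambda(M)\geq\tfrac12,\qquad|M|\leq T^8,\qquad|DM|\leq1/r.
\end{equation}
One step consists of a tilt followed by a stretch.

\emph{The tilt.}
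Let $(y_k,B_k,\chi_k)$ be the partition for $r$, and keep only the balls that meet $K$.
Choose unit vectors $\xi_k,\zeta_k$ and phases $\vartheta_k$, all independently and uniformly.
With $\ell_k=\eps r(y_k)$ and $\theta_k(x)=\langle\xi_k,x\rangle/\ell_k+\vartheta_k$, put
\[
v=\sum_k\chi_k\ell_k\sin\theta_k\,\zeta_k,\qquad Y=\sum_k\chi_k\cos\theta_k\,\zeta_k\otimes\xi_k.
\]
Then $|v|\lesssim\eps r$, $Dv=Y+O(\eps)$ and $|D^2v|\lesssim(\eps r)^{-1}$.
By \eqref{state}, the derivative $\tilde M$ of $\tilde\Theta=\Theta\circ(\id+\eta v)$ satisfies
\begin{equation}
\label{tilted}
\tilde M=M(I+\eta Y+O(\eps)),\qquad|D\tilde M|\leq\eps^{-2}/r.
\end{equation}

\emph{The stretch.}
Let $(\tilde y_l,\tilde B_l,\tilde\chi_l)$ be the partition for $\tilde r=\eps^3r$, and put
\[
H=\sum_l\tilde\chi_l^2\,\tilde M(\tilde y_l)^{-T}.
\]
By \eqref{tilted}, $H=\tilde M^{-T}+O(\eps)$, $|DH|\lesssim\tilde r^{-1}$ and $|D^2H|\lesssim\tilde r^{-2}$.
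Let $r',A,\psi$ be given by Lemma \ref{refine} for $\tilde r$ and $\eps$.
These do not depend on the random choices, and $r'$ is $T^{60n}\delta$-sparse.
Define $\Theta'=\tilde\Theta+\tau H\psi$.
Since $\tau\eps=T^{-3}$ and $r'\leq\eps\tilde r$, the derivative $M'$ of $\Theta'$ satisfies
\[
M'=M^++O(T^{-3}),\qquad|DM'|\leq1/r',\qquad\text{where }M^+=\tilde M+\tau\tilde M^{-T}A.
\]
Moreover $|\Theta'-\Theta|\leq\sup r$, and $\Theta'=\Theta$ at distance more than $\sup r$ from $K$.

\emph{The effect of one step.}
Writing $g=\tilde M^T\tilde M$, we have
\begin{equation}
\label{monotone}
(M^+)^TM^+=g+2\tau A+\tau^2Ag^{-1}A\geq g+2\tau A.
\end{equation}
Hence $M'=M^+(I+O(\eta))$.
At every point, and for every outcome of the random choices,
\begin{equation}
\label{always}
\begin{gathered}
\lambda(M')\geq(1-C\eta)\lambda(M),\qquad|\det M'|\geq(1-C\eta)|\det M|,\\
|M'|\leq(1+C\eta)(|M|+3\tau).
\end{gathered}
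\end{equation}
In particular $\Theta'$ is a diffeomorphism.
For large $T$, \eqref{always} preserves \eqref{state} through all $N$ steps and gives (i).
The gauges decrease geometrically, so (ii) holds whenever $\varrho\geq2r_0$, and this determines $C_0$.

Now fix $x\in K$ with $\lambda(M(x))\leq4T$.
Choose unit vectors $e,\nu$ with $|M(x)e|\leq4T$ and $A(x)\geq\frac1n\nu\otimes\nu$.
For any vector $y$ we have $|M(x)^{-T}y|\geq|\langle y,e\rangle|/(4T)$.
Thus \eqref{tilted} gives, at $x$,
\[
4T\,|\tilde M^{-T}\nu|\geq\bigl|\langle\nu,e\rangle-\eta\langle\nu,Ye\rangle\bigr|-C\eta^2.
\]
The random variable $\langle\nu,Y(x)e\rangle$ is symmetric, is bounded by $C$ and has variance $1/(2n^2)$.
So, with probability at least $c_0=c_0(n)>0$, the right hand side is at least $c\eta$.
In that event
\[
\tau\tr(g^{-1}A)\geq\tfrac\tau n|\tilde M^{-T}\nu|^2\gtrsim T.
\]
Since $\det(g+2\tau A)\geq(1+2\tau\tr(g^{-1}A))\det g$, \eqref{monotone} then gives $|\det M'(x)|\geq2|\det M(x)|$.
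Together with \eqref{always}, this proves
\begin{equation}
\label{det-decay}
\E|\det M'(x)|^{-1}\leq(1-c_0/4)|\det M(x)|^{-1}.
\end{equation}

\emph{Conclusion.}
Let $M_j$ be the derivative after $j$ steps, and let $I_j$ be the set of $i$ for which $\lambda(M_l(x_i))\leq4T$ for all $l\leq j$.
By \eqref{det-decay}, we can fix the random choices in each step so that $\sum_{i\in I_j}a_i|\det M_j(x_i)|^{-1}$ decreases by the factor $1-c_0/4$.
Then
\[
\sum_{i\in I_N}a_i\leq T^{8n}(1-c_0/4)^N\sum_ia_i\leq T^{-8n-2}\sum_ia_i,
\]
provided $C_1$ is large enough.
If $i\notin I_N$, then $\lambda(M_N(x_i))\geq2T$ by \eqref{always}.
The last gauge $r$ is $CT^{-60n}$-sparse and $\overline B(x_i,s_i)\subset K$, so $s_i\leq r(x_i)/2$.
By \eqref{state}, $|M_N-M_N(x_i)|\leq1$ on this ball, and (iii) follows.
\end{proof}

\section{The main argument}
\label{sec-main}

We begin by iterating Lemma \ref{corrugate}.
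A step of amplitude $\alpha$ gains a factor $1+c\alpha^2$ and uses up a factor $\exp(\alpha^{-5})$ of sparseness.
However many steps are taken, the error stays of order $\alpha$.
Large amplitudes are therefore efficient and small amplitudes are accurate.
We obtain both advantages by using the large ones first and letting the small ones correct their errors.

\begin{proposition}
\label{round}
Let $m$ be sufficiently large, depending on $n$ and $q$, and let $R>0$.
Let $E$ be a Borel set with $|E|\leq e^{-m}R^n$ that contains a closed ball $\overline B(y,s)$, and let $\mu$ be a Borel probability measure on $E$.
Then there are a diffeomorphism $\Phi$ with $|\Phi-\id|\leq R$ and a number $\Lambda\geq e^{cm}$ such that
\begin{equation}
\label{round-energy}
\int\kappa(D\Phi/\Lambda)^{2q}\intd\mu\leq1+Cm^{-1/16}
\end{equation}
and
\begin{equation}
\label{round-affine}
|D\Phi(x)D\Phi(y)^{-1}-I|\leq e^{-cm}\qquad\text{whenever }|x-y|\leq e^{cm}s.
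\end{equation}
\end{proposition}

\begin{proof}
Choose a compact $K$ with $\overline B(y,s)\subset K\subset E$ and $\mu(E\setminus K)\leq e^{-(2q+1)m}$.
We start from the normalised restriction of $\mu$ to $K$, the field $M=I$ and the constant gauge $R$, which is $e^{-m}$-sparse.
We may assume that $\alpha_0^5\leq1/(100n)$.

Apply Lemma \ref{corrugate} first $\lfloor\alpha_0^5m/4\rfloor$ times with $\alpha=\alpha_0$, and then $\lfloor m^{3/8}/4\rfloor$ times with $\alpha=m^{-1/8}$.
Each application is to the set, measure, field and gauge produced by the previous one.
All of the gauges are $e^{-m/2}$-sparse, so this is permitted.
Let $\Phi$ be the composition of the maps $S$, and let $\Lambda$ be the product of the factors $(1+t)^{1/2}$.
The final field $M$ satisfies $M\circ\Phi=D\Phi/\Lambda$.
We have $|\Phi-\id|\leq2\alpha_0R\leq R$.
Counting the steps gives
\[
e^{cm}\leq\Lambda\leq L,\qquad\kappa(D\Phi)\leq L,\qquad\text{where }L=e^{m/(100n)}.
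\]

By Lemma \ref{corrugate} (ii), $j$ steps of amplitude $\alpha$ turn the value $\calW$ into at most $(1-t/2)^j\calW+C\alpha$.
Thus $\calW\lesssim1$ after the first group of steps.
After the second group,
\[
\calW\lesssim\exp(-cm^{1/8})+m^{-1/8}.
\]
By \eqref{W-basic} and Cauchy--Schwarz, the contribution of $K$ to \eqref{round-energy} is at most $1+Cm^{-1/16}$.
The contribution of $E\setminus K$ is at most $e^{-m}$.

Finally, $\Phi(K)$ contains $B(\Phi(y),s/L)$, and the last gauge $r$ is $e^{-m/2}$-sparse for $\Phi(K)$.
Hence $r(\Phi(y))\gtrsim e^{m/(2n)}s/L$.
If $|x-y|\leq e^{m/(10n)}s$, it follows that $|\Phi(x)-\Phi(y)|\leq e^{-m/(3n)}r(\Phi(y))$.
So \eqref{round-affine} is a consequence of \eqref{slow}.
\end{proof}

When Proposition \ref{round} is repeated, $m$ decreases geometrically, so the errors in \eqref{round-energy} are summable.
To be able to treat unbounded sets, we keep a ball fixed while doing this.

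\begin{proposition}
\label{relative}
Let $E$ be Borel with $|E|\leq1$, let $\mu$ be a finite Borel measure on $E$ and let $R>0$.
Then there is a diffeomorphism $\Xi$ that is the identity on $B(0,1)$, maps $B(0,R)$ into $B(0,C)$ and satisfies
\[
\int\kappa(D\Xi)^{2q}\intd\mu\leq C\mu(E).
\]
Here $C$ depends only on $n$ and $q$.
\end{proposition}

\begin{proof}
We may suppose that $\mu(E)=1$.
Let $E'=E\cup B(0,2)$, and let $\mu'$ be the sum of $\mu$, the Dirac mass at $0$ and Lebesgue measure on $E'$.
Its total mass is at most $C_1=3+|B(0,2)|$.
Fix a small $\gamma=\gamma(n)>0$ and a large $m_*=m_*(n,q)$.

Starting from $\Xi_0=\id$ and $R_0=R$, we construct diffeomorphisms $\Xi_i$ and radii $R_i$ such that $\Xi_i(B(0,R))\subset B(0,R_i)$ and
\begin{align}
\label{ind-energy}
\int\kappa(D\Xi_i)^{2q}\intd\mu'&\leq2C_1,\\
\label{ind-affine}
|G_i-I|&\leq\gamma\quad\text{on }B(0,2),\qquad\text{where }G_i=D\Xi_i(0)^{-1}D\Xi_i.
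\end{align}
Define $m_i$ by $e^{-m_i}R_i^n=2C_1$, and stop as soon as $m_i<m_*$.

Suppose that $m_i\geq m_*$.
By \eqref{ind-energy}, $|\Xi_i(E')|\leq2C_1$ and $\kappa(D\Xi_i(0))\leq2C_1$.
By \eqref{ind-affine}, $\kappa(D\Xi_i)\leq4C_1$ on $B(0,2)$.
With $y=\Xi_i(0)$ and $s=1/(4C_1)$, it follows that
\[
\overline B(y,s)\subset\Xi_i(B(0,2))\subset B(y,8C_1).
\]
Apply Proposition \ref{round}, with $m_i$ and $R_i$, to the set $\Xi_i(E')$ and the normalised pushforward of $\kappa(D\Xi_i)^{2q}\mu'$ under $\Xi_i$.
Put $\Xi_{i+1}=\Lambda^{-1}\Phi\circ\Xi_i$ and $R_{i+1}=2R_i/\Lambda$.
Then $m_{i+1}\leq(1-c)m_i$.
Thus the process stops, and over all the steps performed,
\[
\sum_im_i^{-1/16}\lesssim m_*^{-1/16}.
\]

As $\kappa$ is submultiplicative, each step multiplies the integral in \eqref{ind-energy} by at most $1+Cm_i^{-1/16}$.
So \eqref{ind-energy} persists if $m_*$ is large.
Next, for $x\in B(0,2)$,
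\[
G_{i+1}(x)=D\Xi_{i+1}(0)^{-1}\bigl[D\Phi(\Xi_i(x))D\Phi(y)^{-1}\bigr]D\Xi_{i+1}(0)\,G_i(x).
\]
By \eqref{round-affine} and $\kappa(D\Xi_{i+1}(0))\leq2C_1$, this equals $(I+O(e^{-cm_i}))G_i(x)$.
So \eqref{ind-affine} persists as well.

At the final index we have $R_i\lesssim1$.
The diffeomorphism $F=D\Xi_i(0)^{-1}(\Xi_i-\Xi_i(0))$ therefore maps $B(0,R)$ into $B(0,C)$ and has $\int\kappa(DF)^{2q}\intd\mu\leq C$.
On $B(0,2)$ it satisfies $|DF-I|\leq\gamma$ and $|F-\id|\leq2\gamma$.
Let $\zeta$ be a fixed smooth cutoff, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$, and put $\Xi=F+\zeta\cdot(\id-F)$.
For small $\gamma$ we have $|D\Xi-I|\leq1/2$ on $B(0,2)$, and $\Xi$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-crumple}]
Since $\kappa\geq1$, we may increase $p$ to an even integer $2q$ with $q\geq n$.
We may also suppose that $E$ is Borel and, by scaling, that $|E|=1$.
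Let $\rho_j=2-2^{-j}$ for $j\geq0$.

Rescale Proposition \ref{relative} by $\rho_j$, apply it to the sum of two normalised measures, and compose with a fixed radial diffeomorphism.
This gives constants $L_j=L_j(n,p)\geq1$ with the following property.
Given $R>0$ and two finite measures $\mu_1,\mu_2$ on a Borel set of volume at most $1$, there is a diffeomorphism $\Xi$ that is the identity on $B(0,\rho_j)$, maps $B(0,R)$ into $B(0,\rho_{j+1})$ and satisfies
\[
\int\kappa(D\Xi)^p\intd\mu_l\leq L_j\,\mu_l(\R^n),\qquad l=1,2.
\]

Starting from $\Psi_0=\id$ and $R_0=1$, we construct diffeomorphisms $\Psi_j$ and radii $R_j$ with $\Psi_j(B(0,R_j))\subset B(0,\rho_j)$.
Writing $E_j=E\setminus B(0,R_j)$ and $t_j=\int_{E_j}\kappa(D\Psi_j)^p$, we have $t_0\leq1$, and we will ensure that $t_j\leq2^{-j}/L_j$ for $j\geq1$.

Given $\Psi_j$, choose $R_{j+1}\geq R_j+1$ so large that
\[
\int_{E_{j+1}}\kappa(D\Psi_j)^p\leq\frac{2^{-j-1}}{L_jL_{j+1}}.
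\]
Let $\mu_1,\mu_2$ be the pushforwards under $\Psi_j$ of $\kappa(D\Psi_j)^p\intd x$ restricted to $E_j$ and $E_{j+1}$ respectively.
Both are measures on $\Psi_j(E_j)$, which has volume at most $t_j\leq1$.
Take $\Xi$ as above, with $B(0,R)\supset\Psi_j(B(0,R_{j+1}))$, and put $\Psi_{j+1}=\Xi\circ\Psi_j$.
Then $t_{j+1}\leq2^{-j-1}/L_{j+1}$, we have $\Psi_{j+1}=\Psi_j$ on $B(0,R_j)$, and $\int_{E_j}\kappa(D\Psi_{j+1})^p\leq L_jt_j$.

The maps $\Psi_j$ are eventually constant on each ball, so they converge to a smooth embedding $\Psi\colon\R^n\to B(0,2)$.
It satisfies
\[
\int_E\kappa(D\Psi)^p\leq1+\sum_{j\geq0}L_jt_j\leq2+L_0.\qedhere
\]
\end{proof}

We now iterate Lemma \ref{stretch}.
The parameter $T$ must grow fast enough for the losses $1/T$ to be summable, but slowly enough for $\exp(C_0\log^2T)$ to be beaten by geometric decay.

\begin{proof}[Proof of Theorem \ref{thm-stretch}]
Let $p=8n+2$.
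Subdivide a Whitney decomposition of $V$ into closed cubes $Q_i$, locally finite in $V$, on each of which $\max d\leq2\min d$.
Let $x_i$ be the centre of $Q_i$, and put $s_{i,0}=\operatorname{diam}Q_i$ and $d_{i,0}=2\max_{Q_i}d$.
For $k\geq1$ let $T_k=(k+k_0)^2$, where $k_0=k_0(n)$ is so large that $T_k\geq\max\{T_0,3\}$ and $\prod_k(1-1/T_k)\geq1/2$.
Put $s_{i,k}=s_{i,0}(T_1\cdots T_k)^8$.

Starting from $\Theta_0=\id$, we construct $(T_1\cdots T_k)^8$-Lipschitz diffeomorphisms $\Theta_k$ and numbers $d_{i,k}$.
Call $i$ \emph{active} at time $k$ if $d_{i,k}>1$, and let
\[
P_k=\sum_{i\text{ active at time }k}s_{i,k}^n\,d_{i,k}^p.
\]
Then $P_0\lesssim P$.
If no index is active, we make no further changes.

Otherwise, given $\Theta_{k-1}$, choose finitely many active indices whose terms account for all but $T_k^{-p}P_{k-1}$ of the sum $P_{k-1}$.
Apply Lemma \ref{stretch} with $T=T_k$ to the balls $\overline B(\Theta_{k-1}(x_i),s_{i,k-1})\supset\Theta_{k-1}(Q_i)$, using these terms as weights.
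Let $\Theta_k$ be $\Theta_{k-1}$ followed by the resulting map.
Put $d_{i,k}=d_{i,k-1}/T_k$ for the chosen indices that are not exceptional in Lemma \ref{stretch} (iii), and $d_{i,k}=d_{i,k-1}$ for all other indices.
Then
\[
P_k\leq T_k^{8n}\cdot3T_k^{-p}P_{k-1}\leq\tfrac12P_{k-1}.
\]
By Lemma \ref{stretch} (i) and (iii),
\begin{equation}
\label{progress}
\lambda(D\Theta_k)\geq\tfrac12\ \text{ on }\R^n,\qquad\lambda(D\Theta_k)\geq\frac{d_{i,0}}{2d_{i,k}}\ \text{ on }Q_i.
\end{equation}
The number $\varrho_k$ from the $k$th application of the lemma satisfies
\[
\varrho_k\leq\exp(C_0\log^2T_k)\,(2^{1-k}P_0)^{1/n}.
\]
Hence $\sum_k\varrho_k\lesssim P^{1/n}$, and $\Theta_k$ converges uniformly to a map $\Theta$ with $|\Theta-\id|\lesssim P^{1/n}$.
By \eqref{progress}, each $\Theta_k^{-1}$ is 2-Lipschitz, so $\Theta$ is injective.

An index that is active at time $k$ satisfies $s_{i,0}^n\leq P_k$.
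So each index is eventually inactive, and from then on $\lambda(D\Theta_k)\geq d$ on $Q_i$ by \eqref{progress}.
Given $x\in V$, choose a ball $B(x,2t)\subset V$ that meets only finitely many cubes.
For large $k$ none of these cubes is active.
The images under $\Theta_k$ of the active centres are then at distance at least $t/2>\varrho_{k+1}$ from $\Theta_k(B(x,t))$.
By Lemma \ref{stretch} (ii), the sequence $\Theta_k$ is eventually constant on $B(x,t)$.
Therefore $\Theta$ is smooth on $V$, with $\lambda(D\Theta)\geq d$.
\end{proof}

It remains to compose the two maps.

\begin{proof}[Proof of Theorem \ref{thm-sponge}]
We may suppose that $U$ is nonempty.
Let $\Psi$ be given by Theorem \ref{thm-crumple} for $E=U$ and $p=9n+2$.
On the open set $V=\Psi(U)$ define $d=\kappa(D\Psi)\circ\Psi^{-1}$.
Since $|\det D\Psi|\leq\kappa(D\Psi)^n$,
\[
\int_Vd^{8n+2}\leq\int_U\kappa(D\Psi)^{9n+2}\lesssim|U|.
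\]
Let $\Theta$ be given by Theorem \ref{thm-stretch}, and put $\Phi=\Theta\circ\Psi$ on $U$.
This is a smooth embedding, and
\[
\lambda(D\Phi)\geq(d\circ\Psi)\,\lambda(D\Psi)\geq1.
\]
Finally, $V\subset B(0,2|U|^{1/n})$ and $|\Theta-\id|\lesssim|U|^{1/n}$, so $\Phi(U)\subset B(0,C_n|U|^{1/n})$.
\end{proof}

\end{document}
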